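\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{ques}{Question}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title[Unramified extensions of bounded root discriminant]{Unramified extensions over number fields of bounded root discriminant}
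\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Galois theory; unramified extensions; root discriminant; Shimura curves}

\begin{abstract}
We prove that there is an absolute constant $C$ such that every finite group is the Galois group of an unramified extension of a number field of root discriminant at most $C$. All of these extensions can be found inside one Galois extension of $\qq$ with finitely many ramified primes. They are obtained from torsion points on Jacobians of cyclic \'etale covers of Shimura curves. A parity argument for hermitian Galois modules, which compares two primes of bad reduction, shows that the resulting Galois groups involve arbitrarily large alternating groups.
\end{abstract}
\maketitle

\section{Introduction}
Class field theory describes the abelian quotients of the \'etale fundamental group of a ring of integers, and by Golod and Shafarevich its pro-$p$ quotients can be infinite. Its nonsolvable quotients are much harder to reach. Every finite group $G$ is the Galois group of an unramified extension of some number field $M$ \cite{Fr}, and the problem is to keep $M$ small. K\"onig, Neftin and Sonn \cite{KNS} measure the size of $M$ by its degree and consider:

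\begin{ques}\label{q:deg}
Can $M$ be chosen quadratic, for every $G$?
\end{ques}

The answer is affirmative for symmetric and alternating groups (see \cite{Ke}), and for the almost simple groups and wreath products treated in \cite{KNS}. For solvable groups there are bounds on the degree in terms of the exponent, see \cite{Ko}. No bound independent of $G$ is known, even for abelian groups.

The other classical measure of size is the \emph{root discriminant} $\rd(M)=|d_M|^{1/[M:\qq]}$. It suits the problem well, since it is constant in unramified extensions. The two measures cannot be bounded simultaneously, because only finitely many fields $M$ would then be available, each with a finite class group. Thus Question \ref{q:deg} has the following counterpart.

\begin{ques}\label{q:rd}
Can $\rd(M)$ be bounded independently of $G$?
\end{ques}

The standard families of bounded root discriminant are Golod--Shafarevich towers and their variants with ramification of bounded depth \cite{HM}, \cite{HMR}. These are pro-$p$ extensions, and they answer Question \ref{q:rd} for $p$-groups with $p$ fixed, cf.\ Section \ref{sec:red}. Leshin \cite{Le} asks whether alternating groups of unbounded degree occur with bounded root discriminant, even over a fixed base field. Nonsolvable fields with few ramified primes arise from Hilbert modular forms \cite{De} and from Hurwitz spaces \cite{RV}, but fixing the ramified primes does not bound the wild ramification. In this paper we answer Question \ref{q:rd} for all finite groups.

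\begin{thm}\label{main}
There exist a constant $C$ and a Galois extension $\Omega/\qq$, unramified outside a finite set of primes, such that:
\begin{enumerate}
\item[a)] every number field in $\Omega$ has root discriminant at most $C$;
\item[b)] for every finite group $G$ there are number fields $M\subseteq L\subset\Omega$ such that $L/M$ is Galois with group $G$ and unramified at all finite and infinite primes.
\end{enumerate}
\end{thm}

The degree of our $M$ grows quickly with $G$, so Question \ref{q:deg} remains open. We also do not obtain the fixed base field asked for in \cite{Le}, and we make no attempt to compute $C$.

The fields are constructed as follows. Over each layer of a tame totally real tower we take a Shimura curve. Its genus grows along the tower, while its bad primes lie over a fixed finite set. We pass to a cyclic \'etale cover of fixed degree, and let the Galois group act on the $\ell$-torsion of its Jacobian, for a fixed $\ell$. Fontaine's bound \cite{Fo} and $p$-adic uniformization bound the depth of the ramification independently of the genus (Proposition \ref{ram}).

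The main difficulty is to show that the Galois image is large. There is no parameter to specialize, so Hilbert's irreducibility theorem is not available. Instead we compare two primes. Inertia at a prime over $2$ forces every self-dual composition factor of the representation to have even dimension. At a prime of totally degenerate reduction, we choose the cover so that Frobenius has exactly two self-dual irreducible blocks, of odd dimensions $3$ and $d$. The two blocks must then belong to the same composition factor (Lemma \ref{parity}), and for large $d$ this produces large alternating subquotients (Lemma \ref{group}).

Several ingredients have precedents. Arithmetic groups over the layers of a class field tower were used by Belolipetsky and Lubotzky \cite{BL} to count manifolds. Roberts and Venkatesh \cite{RV} fix the bad primes by fixing the group of a cover while its genus grows. Deducing a large Galois image from an element of small rank supplied by a degenerate fibre is a familiar method, see for instance \cite{Ha}. Recently Keller and Pagano \cite{KP} constructed, by a Golod--Shafarevich argument, curves over $\qq$ of unbounded genus with a fixed set of bad primes. Our Shimura curves play a similar role, and we do not use their construction.

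\section{A reduction and first examples}\label{sec:red}

\subsection*{Reduction}
A group \emph{involves} $G$ if one of its subgroups has $G$ as a quotient. Every finite group embeds into $A_a$ for large $a$. If $R$ is normal in $\Pi$, then a simple group involved in $\Pi$ is involved in $R$ or in $\Pi/R$.

Let $I_p^u$ denote the ramification subgroups of $\Gal(\overline{\qq}_p/\qq_p)$ in the upper numbering. A Galois extension $L/\qq$ has \emph{depth at most $u$} if, for every $p$ and every $u'>u$, the group $I_p^{u'}$ acts trivially on $L$. If such an $L$ is finite and unramified outside $S$, the formula for the different gives
\begin{equation}\label{eq:rd}
\rd(L)\le \prod_{p\in S}p^{1+u}.
\end{equation}

We shall carry out the same construction twice, with the triples of primes
\begin{equation}\label{eq:triples}
(m,\ell,N)=(5,19,3)\qquad\text{and}\qquad (m,\ell,N)=(7,13,11).
\end{equation}
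The triples are disjoint, and both satisfy $2m\mid \ell+1$ and $3\mid\ell-1$.

\begin{lemma}\label{tower}
There is a tower $F_1\subset F_2\subset\cdots$ of totally real, tame Galois extensions of $\qq$, unramified outside a fixed finite set $S_0$, in which all primes up to $19$ split completely, and which has the following property. For each triple in \eqref{eq:triples} there are infinitely many primes $q\notin S_0$ such that $q\equiv1\bmod m$, the order of $q$ modulo $\ell$ is $3$, and the residue degree $f_j$ of $q$ in $F_j$ satisfies $f_j\to\infty$ and $f_j/[F_j:\qq]\to0$.
\end{lemma}

\begin{proof}
Let $p$ be an odd prime and $T$ a finite set of primes. By \cite[Theorem 1.1]{Sc} there is a finite set $S_0$, disjoint from $T$, such that the maximal pro-$p$ extension $F_\infty/\qq$ which is unramified outside $S_0$ and completely split at $T$ has a Galois group of cohomological dimension $2$. This group is thus nontrivial and torsion free. Take $p=17$, let $T$ consist of the primes up to $19$, and let the $F_j\ne\qq$ be finite Galois subextensions exhausting $F_\infty$. They are totally real since their degrees are odd, and tame since $17\in T$.

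As $F_\infty$ is unramified at $m$ and $\ell$, it is linearly disjoint from $\qq(\mu_{m\ell})$. By Chebotarev's theorem, infinitely many $q$ satisfy the congruences and have nontrivial Frobenius in $F_\infty$. The decomposition group of such a $q$ is isomorphic to $\zz_{17}$, so $f_j\to\infty$. It has infinite index, because every $\zz_{17}$-extension of a number field is ramified over $17$. Hence $f_j/[F_j:\qq]\to0$.
\end{proof}

Fix the tower, and for each triple fix such a prime $q>19$, the two being different. The remaining sections prove:

\begin{prop}\label{key}
For each triple there is a constant $u$ with the following property. Given $a\ge5$, for all sufficiently large $j$ there is a finite Galois extension $L/\qq$ containing $F_j$ such that:
\begin{enumerate}
\item[i)] $\Gal(L/F_j)$ involves $A_a$;
\item[ii)] $L/F_j$ is unramified at the finite primes not dividing $2Nm\ell q$, and its ramification indices over $2$ divide $3$ times a power of $\ell$;
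\item[iii)] $L/\qq$ has depth at most $u$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
Let $S$ consist of $S_0$, the primes up to $19$ and the two primes $q$. Choose $u$ which works for both triples and bounds the depth of $\qq(\mu_3,\sqrt[3]{2})$. Let $\Omega$ be the compositum of all finite Galois extensions of $\qq$ which are unramified at the finite primes outside $S$ and have depth at most $u$. Then a) follows from \eqref{eq:rd}.

Embed $G$ into $A_a$ with $a\ge5$, choose $j$ large enough for both triples, and put $K_0=F_j(\mu_3,\sqrt[3]{2})$. Let $L_1,L_2\subset\Omega$ be the composita of $K_0$ with the two fields given by the proposition. Since $K_0/F_j$ is solvable, both groups $\Gal(L_i/K_0)$ involve $A_a$.

At every prime of $K_0$, the ramification indices in $L_1$ and $L_2$ are coprime. Indeed, over $2$ they are powers of $19$ and of $13$ respectively, by Abhyankar's lemma. At any other finite prime one of them is $1$, and $K_0$ has no real primes. In particular $L_0=L_1\cap L_2$ is unramified over $K_0$. If $\Gal(L_0/K_0)$ involves $A_a$, we are done.

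Otherwise both groups $\Pi_i=\Gal(L_i/L_0)$ involve $A_a$, so there are subgroups $D_i\le\Pi_i$ and epimorphisms $\pi_i:D_i\to G$. The subgroup
$$D=\{(x_1,x_2)\in D_1\times D_2:\ \pi_1(x_1)=\pi_2(x_2)\}$$
of $\Gal(L_1L_2/L_0)=\Pi_1\times\Pi_2$ maps onto $G$. If $(x_1,x_2)\in D$ lies in an inertia group, then $x_1$ and $x_2$ have coprime orders, so their common image in $G$ is trivial. We may therefore take for $M$ and $L$ the fixed fields of $D$ and of $\ker(D\to G)$.
\end{proof}

\subsection*{Basic examples}
A Golod--Shafarevich pro-$p$ group contains a free pro-$p$ group of rank $2$ \cite{Ze}. Hence every finite $p$-group occurs between two subfields of a single suitable $p$-class field tower. The resulting bound on the root discriminant depends on $p$.

The $\ell$-torsion of the Jacobian of a Shimura curve gives nonsolvable examples. However, its composition factors over $\overline{\ff}_\ell$ have dimension at most $2$, so large alternating groups are not involved. This is why we need covers which are not given by congruence conditions.

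\section{Frobenius elements over function fields}\label{sec:ff}

\subsection{Hermitian eigenspaces -- Setup}\label{sec:herm}
From now on we fix a triple $(m,\ell,N)$ and its prime $q$. Let $k=\ff_{\ell^2}$, with conjugation $\bar x=x^\ell$. Let $Y$ be a smooth projective connected curve over an algebraically closed field of characteristic $0$ or $q$, with an action of $\mu_m$ or $\mu_{2m}$, and let $\chi$ be a faithful character of this group with values in $k^\times$. Since $2m\mid\ell+1$, we have $\bar\chi=\chi^{-1}$. A constant multiple of $x\cup\bar y$ is therefore a nondegenerate hermitian form on the eigenspace $H^1(Y,k)^\chi$. Galois automorphisms commuting with the group action are similitudes of this form. Their multiplier is given by the action on $H^2(Y,\ff_\ell)=\ff_\ell(-1)$. Frobenius will always mean geometric Frobenius.

For each odd prime $e$, use Zsigmondy's theorem to choose a prime $r_e$ modulo which $\ell$ has order $2e$. Then $r_e>e+1$ and $r_e\nmid 2m$. Moreover $r_e$ divides $\ell^{2i}-1$ if and only if $e\mid i$.

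\begin{defi}
Let $d\ge7$ be a prime. A monic polynomial over $k$ has \emph{type $(3,d)$} if it is a product $P_3P_d$, where $P_e$ has degree $e$ and has a root of multiplicative order divisible by $r_e$.
\end{defi}

The factors $P_3$ and $P_d$ are then irreducible. If the characteristic polynomial of $g$ has type $(3,d)$, then so does that of $g^i$ for every $i$ prime to $r_3r_d$.

\subsection{Cyclic covers of the line}
Put $D=d+3$, an even number. For distinct elements $t,a_1,\dots,a_D$ of a field, let $C_t$ be the smooth projective curve given by
\begin{equation}\label{eq:curve}
y^m=(z-t)^2\prod_{i=1}^{D}(z-a_i)^{(-1)^i}.
\end{equation}
It is a $\mu_m$-cover of $\pp^1$ with the $D+2$ branch points $t,a_1,\dots,a_D,\infty$. Hence $V=H^1(\overline C_t,k)^\chi$ has dimension $D$. For fixed $a_i$, these spaces form a local system on the $t$-line with the $a_i$ removed.

\begin{lemma}\label{monodromy}
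In characteristic $0$ or $q$, the geometric monodromy group of this local system contains $SU(V)$.
\end{lemma}

\begin{proof}
In characteristic $q$ we lift the $a_i$ to the Witt vectors. By tame specialization \cite[8.17]{Ka}, the local system is tame and has the same geometric monodromy group as its lift. So we may work over $\mathbb C$.

There $V$ is dual to the first homology of a rank one local system on the punctured $z$-line, all of whose local monodromies are nontrivial. We use Pochhammer's description of it, see \cite[Sections 2 and 9]{DM}; the computation is valid over $\zz[\mu_m,1/m]$ and hence over $k$. A basis is given by arcs $\delta_i$ from $t$ to $a_i$ which meet only at $t$. The loop of $t$ around $a_i$ acts as a unitary pseudo-reflection along $\delta_i$, with eigenvalue $\zeta^{2+(-1)^i}$, where $\zeta$ is a primitive $m$-th root of unity. As $m\ge5$, it has order $m$. For $i\ne j$, the pairing of $\delta_i$ and $\delta_j$ comes from their common endpoint and equals a root of unity divided by $1-\zeta^2$. In particular it is nonzero.

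Over $\bar k$, a nonzero invariant subspace is not orthogonal to every $\delta_i$. So it contains one of them, and then all of them. The monodromy group is therefore absolutely irreducible. It is also primitive, since a pseudo-reflection of odd order stabilizes each summand of a system of imprimitivity.

By Wagner's theorem \cite{Wa} (see also \cite[Section 1]{KM}), a finite primitive irreducible subgroup of $GL_D(\overline{\ff}_\ell)$ with $D>8$, generated by pseudo-reflections of prime order different from $2$ and $\ell$, contains a conjugate of $SL_D(\ell^b)$ or $SU_D(\ell^b)$ for some $b$. Our group lies in $U_D(\ell)$, so the orders of the Sylow $\ell$-subgroups give $b=1$. The eigenvalues of an isometry are stable under $\lambda\mapsto\lambda^{-\ell}$. This excludes $SL_D(\ell)$, which contains $\mathrm{diag}(\omega,\omega,\omega,1,\dots,1)$ with $\omega\in\ff_\ell^\times$ of order $3$. Finally, a conjugate of $SU_D(\ell)$ inside $U(V)$ is perfect and has the same order as $SU(V)$, so it equals $SU(V)$.
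\end{proof}

\begin{prop}\label{frob}
Let $\kappa$ be a finite field of characteristic $q$ which is sufficiently large in terms of $d$, and let $\chi:\mu_m(\kappa)\to k^\times$ be faithful. Then there are distinct $t,a_1,\dots,a_D\in\kappa$ such that the characteristic polynomial of the Frobenius of $\kappa$ on $H^1(\overline C_t,k)^\chi$ has type $(3,d)$.
\end{prop}

\begin{proof}
Choose any distinct $a_i\in\kappa$. The local system is trivialized by a tame cover of the $t$-line whose degree and genus are bounded in terms of $d$. By Chebotarev's theorem for function fields and Lemma \ref{monodromy}, there is a coset of $SU(V)$ in the group of similitudes all of whose elements are conjugate to Frobenius elements at points $t\in\kappa\setminus\{a_1,\dots,a_D\}$. It remains to find a suitable element in every coset.

Let $k_e$ be the extension of $k$ of degree $e$, with the hermitian form $\operatorname{Tr}_{k_e/k}(xy^{\ell^e})$. A nondegenerate hermitian space over $k$ is determined by its dimension, so $V\cong k_3\oplus k_d$. The group $T=\mu_{\ell^3+1}\times\mu_{\ell^d+1}$ acts by isometries, and the determinant maps it onto $\mu_{\ell+1}$. Scalars realize all multipliers. Thus every coset meets $k^\times T$. The elements of $T$ of orders $r_3$ and $r_d$ lie in $SU(V)$. Multiplying by them if necessary, we obtain an element whose components in $k_3^\times$ and $k_d^\times$ have orders divisible by $r_3$ and $r_d$ respectively.
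\end{proof}

\section{Cyclic covers of Shimura curves}

\subsection{Shimura curves and their covers -- Setup}
Write $F=F_j$, $n=[F:\qq]$ and $f=f_j$. Choose primes $v\mid q$ and $v_0\mid 2$ of $F$, and let $\kappa$ be the residue field of $v$. Let $\Sigma$ consist of $v$ and the $n$ primes over $m$. Since $(n-1)+(n+1)$ is even, there is a quaternion algebra $B/F$ ramified exactly at $\Sigma$ and at all real primes but one.

Let $U=\prod_wU_w\subset\widehat B^\times$, where $U_w=1+NM_2(\zz_N)$ for $w\mid N$, and $U_w$ is the unit group of a maximal order otherwise. Let $U'$ be the kernel of the sign character
$$U\to U_{v_0}=GL_2(\zz_2)\to GL_2(\ff_2)\cong S_3\to\{\pm1\}.$$
We denote by $\Sh_U$ and $\Sh_{U'}$ the quotients by the centre $\widehat F^\times$ of the canonical models over $F$ of the Shimura curves of levels $U$ and $U'$.

The geometric components of $\Sh_U$ are permuted through the Artin map by the group $F_+^\times\backslash\widehat F^\times/\nrd(U)\widehat F^{\times2}$. So they are defined over an abelian extension $K/F$ of exponent at most $2$, unramified at the finite primes not dividing $N$. Fix a component $X/K$. Since $\nrd(U')=\nrd(U)$, its preimage $X'\subseteq\Sh_{U'}\otimes K$ is geometrically connected. The Fuchsian group of $X$ embeds into the kernel of $PGL_2(\zz_N)\to PGL_2(\ff_N)$, which is torsion free. Hence $X$ has genus at least $2$, and $X'\to X$ is an \'etale double cover.

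We use the following three facts about a finite prime $w$ of $F$.

\begin{enumerate}
\item[(S1)] \emph{Good reduction.} If $w\notin\Sigma$ and $w\nmid N$, then $X$ has good reduction over $w$. If also $w\ne v_0$, so does $X'$. For sufficiently small level away from $w$ this is proved in \cite{Ca1}, and good reduction passes to quotients of positive genus \cite[Corollary 4.10]{LL}.

\item[(S2)] \emph{Local-global compatibility.} The group $H^1(\overline{\Sh}_{U'},\overline{\qq}_\ell)$ is a sum of terms $\pi^{U'}\otimes\rho_\pi$, with $\pi$ automorphic and $\rho_\pi$ of dimension $2$. For $w\notin\Sigma$, $w\nmid\ell$, the restriction of $\rho_\pi$ at $w$ is the local Langlands parameter of $\pi_w$, up to duality and an unramified twist \cite{Ca2}.

\item[(S3)] \emph{$p$-adic uniformization.} Let $w\in\Sigma$, let $E_0/F_w$ be the unramified quadratic extension, and let $\cH_w=\pp^1\setminus\pp^1(F_w)$ be Drinfeld's half plane. For any $F$-embedding $K\to E_0$, the cover $X'\to X$ becomes isomorphic over $E_0$ to $\Gamma'\backslash\cH_w\to\Gamma\backslash\cH_w$. Here $\Gamma'$ has index $2$ in a discrete cocompact group $\Gamma\subset PGL_2(F_w)$ of the following form \cite{Ce}, \cite[Section 5]{Va}. Let $B_0$ be the totally definite quaternion algebra ramified at the finite primes in $\Sigma\setminus\{w\}$. Then $\Gamma$ is the image of the group of $b\in B_0^\times$ which lie, away from $w$, in a fixed conjugate of $U\widehat F^\times$, and for which $w(\nrd b)$ is even.
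\end{enumerate}

We draw two consequences from (S2), using the description of depth zero representations in \cite{BH}. First, for $w\mid N$ each $\pi_w$ that occurs has depth zero, so $\rho_\pi$ is tame. Hence $X'$ acquires semistable reduction over a tame extension of $F_w$. Second, let $\cN$ be the rank one local system on $X$ defined by $X'\to X$. If $\pi$ contributes to its cohomology, then $\pi_{v_0}$ contains the sign character of $GL_2(\ff_2)$. This is the cuspidal representation attached to the two characters of order $3$ of $\ff_4^\times$. Therefore:
\begin{equation}\label{eq:three}
\begin{gathered}
\text{inertia at $v_0$ acts on $H^1(\overline X,\cN)$ as a sum of copies}\\
\text{of its two characters of order $3$.}
\end{gathered}
\end{equation}
This holds with coefficients in $\overline{\qq}_\ell$, and by reduction with coefficients in $k$.

The groups $\Gamma$ in (S3) are torsion free, again because of the level at $N$. So they are free groups acting freely on the Bruhat--Tits tree, and the quotient graphs are bipartite.

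Now let $0\ne\theta\in H^1(\overline X,\mu_m)$, and let $\overline Y\to\overline X$ be the fibre product of the corresponding torsor with $\overline X{}'$. It is a connected \'etale cover with group $\mu_{2m}$. For a faithful character $\chi:\mu_{2m}\to k^\times$ put
$$H=H^1(\overline Y,k)^\chi.$$
Let $K_1=K(\mu_m,J_X[m])$, where $J_X$ is the Jacobian. The action on $\overline X$ of an element of $\Gal(\overline F/K_1)$ lifts to $\overline Y$. The lifts commute with $\mu_{2m}$ and are unique up to $\mu_{2m}$. Let $\Pi_\theta$ be the group of similitudes of $H$ induced by all these lifts. Its image in $PGL(H)$ is the Galois group of a finite extension $L_\theta/K_1$.

If $E\supseteq K_1$ is a field with $X'(E)\neq\emptyset$, then the Galois invariant torsor $\overline Y\to\overline X{}'$ descends to a $\mu_m$-torsor $Y\to X'_E$. Any such model provides lifts of the elements of $\Gal(\overline E/E)$. An element acting trivially on $H^1(\overline Y,\ff_\ell)$ through such a lift acts trivially on $L_\theta$.

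\subsection{Ramification}
Each assertion in the next proposition concerns all primes of $\overline F$ over $w$. It therefore applies equally to the Galois closure of $L_\theta$ over $F$.

\begin{prop}\label{ram}
Let $\theta$ and $\chi$ be arbitrary, and let $w$ be a finite prime of $F$.
\begin{enumerate}
\item[a)] If $w\nmid Nm\ell$ and $w\ne v,v_0$, then $L_\theta/F$ is unramified at $w$.
\item[b)] If $w\mid\ell$, then $I_\ell^u$ acts trivially on $L_\theta$ for $u>1/(\ell-1)$.
\item[c)] If $w\mid N$ or $w=v$, then $L_\theta/F$ is tame at $w$.
\item[d)] Inertia at $v_0$ acts on the Galois closure through a group whose order divides $3$ times a power of $\ell$. Moreover, $\Pi_\theta$ contains an isometry $\tau$ all of whose eigenvalues have order $3$.
\item[e)] If $w\mid m$, then $I_m^u$ acts trivially on $L_\theta$ for all $u$ exceeding a constant which depends only on $m$ and $\ell$.
\end{enumerate}
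\end{prop}

\begin{proof}
In cases a) and b), the curves $X$ and $X'$ have good reduction and $w\nmid m$. So $K_1/F$ is unramified at $w$, and over $F_w^{\rm ur}$ the torsor $\overline Y\to\overline X{}'$ comes from a torsor over the smooth model of $X'$. This gives a model of $Y$ with good reduction, which proves a). In case b), $J_Y[\ell]$ extends to a finite flat group scheme killed by $\ell$ over an absolutely unramified base, and the assertion is Fontaine's bound \cite[Th\'eor\`eme A]{Fo}.

In case c) the residue characteristic does not divide $2m\ell$, and $X'$ becomes semistable over a tame extension. Over a further tame extension it has a rational point and $J_{X'}[m]$ is rational, and hence so is $J_X[m]$. Thus $Y$ has a model over a tame extension. By Abhyankar's lemma, after one more tame extension the normalization in $Y$ of the semistable model of $X'$ is semistable. Wild inertia therefore acts trivially on $H^1(\overline Y,\ff_\ell)$.

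For d), note that $X$ has good reduction at $v_0$, so $K_1/F$ is unramified there. Work over $F_{v_0}^{\rm ur}$, with Galois group $I$, and let $X_s$ be the special fibre of the smooth model of $X$. The class $\theta$ comes from a torsor over this model. Hence $H=H^1(\overline X,\cN\otimes\cL)$, where $\cL$ is a rank one local system on the whole model. The nearby cycles satisfy $R\Psi(\cN\otimes\cL)=R\Psi(\cN)\otimes\cL|_{X_s}$, with $I$ acting on the first factor.

Fix $\sigma\in I$ and $\lambda\in\bar k^\times$. After enlarging the coefficient field, let $\Psi^i_\lambda$ be the generalized $\lambda$-eigensheaf of $\sigma$ on $R^i\Psi(\cN)$. As $\cN\otimes\cL$ is geometrically nontrivial, its $H^0$ and $H^2$ vanish. So the multiplicity of $\lambda$ as an eigenvalue of $\sigma$ on $H$ is
$$-\sum_i(-1)^i\,\mathrm{EP}(X_s,\Psi^i_\lambda\otimes\cL),$$
where $\mathrm{EP}$ is the Euler--Poincar\'e characteristic. Tensoring with $\cL$ changes neither the dimensions of the stalks nor the Swan conductors. By the Grothendieck--Ogg--Shafarevich formula, the displayed number is unchanged if $\cL$ is omitted. Thus $\sigma$ has the same characteristic polynomial on $H$ as on $H^1(\overline X,\cN)$. By \eqref{eq:three}, the normal subgroup of index $3$ in $I$ acts on $H$ by unipotent elements, hence through an $\ell$-group, and any element outside it gives the required $\tau$.

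For e), we have $F_w=\qq_m$. Let $E_0$ be as in (S3), and let $E_{i+1}$ be the finite extension obtained by adjoining to $E_i$ all $m$-th roots of its elements. Over $E_0$, the Jacobian of the Mumford curve $X$ is the quotient of a split torus by a lattice of rational points. So $K_1\subset E_1$. Also $\cH_w(E_0)\ne\emptyset$. Hence $Y$ has a model which is a $\mu_m$-torsor over $X'_{E_1}$.

Normalize the absolute value by $|m|=m^{-1}$. Let $\cU\subset\cH_w$ be the affinoid lying over the closed edge of the tree which joins the discs $|z|\le1$ and $|z|\le m^{-1}$. On $\cU$ we have $|z|\le1$, and $|z-a|\ge m^{-1}$ for all $a\in\qq_m$. It is contained in the affinoid
$$\cW=\{z:\ |z|\le m^2,\ \ |z-a|\ge m^{-3}\text{ for all }a\in\qq_m\}\subset\cH_w,$$
which is a closed disc with finitely many open discs removed. Fix centres $b_1,\dots,b_s\in\qq_m$ of the latter.

The ring of functions on $\cW_{E_1}$ is a principal ideal domain, so every $\mu_m$-torsor over it is obtained by extracting an $m$-th root of a unit. By \cite[Chapter 2]{FvdP}, a unit has the form $c\prod_i(z-b_i)^{n_i}(1+h)$, where $c\in E_1^\times$ and
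$$h=\sum_{r\ge1}c_r(m^2z)^r+\sum_i\sum_{r\ge1}c_{i,r}\Big(\frac{m^3}{z-b_i}\Big)^r,\qquad |c_r|,|c_{i,r}|<1.$$
On $\cU$ we get $|h|\le m^{-2}<m^{-m/(m-1)}$, so $1+h$ is an $m$-th power there. Consequently, over $E_2$, the restriction of the torsor to $\cU$ is one of the finitely many torsors
$$y^m=\prod_i(z-b_i)^{n_i},\qquad 0\le n_i<m.$$
Consider their total spaces, together with the parts lying over the two end vertices of the edge. Since $\ell\ne m$, the geometric cohomology groups of these finitely many smooth affinoids with coefficients in $\ff_\ell$ are finite Galois modules \cite{Be}, \cite{Hu}. Choose a finite extension $E/E_2$ whose absolute Galois group acts trivially on all of them. It depends only on $m$ and $\ell$.

Each edge $\epsilon$ of the quotient of the tree by $\Gamma'$ is the image of our standard edge under some element of $PGL_2(\qq_m)$. This element defines a map $\cW\to X'$. Its restriction to $\cU$ is an open immersion, since the quotient graph has no loops. The images of $\cU$ form an admissible covering of $X'$, and they overlap only over vertices. Let $Y_\epsilon$ be their preimages in $Y$. The covering gives an equivariant exact sequence
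$$0\to\check H^1(\{\overline Y_\epsilon\},\ff_\ell)\to H^1(\overline Y,\ff_\ell)\to\prod_\epsilon H^1(\overline Y_\epsilon,\ff_\ell),$$
where the first term is a subquotient of $\prod_{\epsilon\ne\epsilon'}H^0(\overline Y_\epsilon\cap\overline Y_{\epsilon'},\ff_\ell)$. By the choice of $E$, the group $\Gal(\overline E/E)$ acts trivially on the outer terms. It thus acts on the middle term through an $\ell$-group, and its wild inertia subgroup acts trivially. That subgroup contains $I_m^u$ once $u$ is large in terms of $E$.
\end{proof}

\subsection{General criteria}
The next two lemmas are purely group theoretic.

\begin{lemma}\label{parity}
Let $\Pi$ be a group of similitudes of a nondegenerate hermitian space $H$ over $k$. Assume that $\Pi$ contains
\begin{enumerate}
\item[i)] an isometry $\tau$ all of whose eigenvalues have order $3$;
\item[ii)] an element $\phi$ with multiplier $Q\ne1$ and characteristic polynomial
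$$P_3(T)P_d(T)(T-1)^b(T-Q)^{b'},$$
where $P_3P_d$ has type $(3,d)$.
\end{enumerate}
Then $H$ has a composition factor $W$ on which the characteristic polynomial of $\phi$ is divisible by $P_3P_d$.
\end{lemma}

\begin{proof}
Let $\nu:\Pi\to\ff_\ell^\times$ be the multiplier. For a $k[\Pi]$-module $W$, let $W^\dagger$ be its conjugate dual twisted by $\nu$. This operation is exact, and $H^\dagger\cong H$. If $\lambda$ runs through the eigenvalues of $g$ on $W$, then $\nu(g)\lambda^{-\ell}$ runs through those on $W^\dagger$.

For $g=\phi$ this substitution interchanges $1$ and $Q$. It permutes the irreducible factors of the characteristic polynomial on $H$ and preserves their degrees, so it fixes $P_3$. Let $W$ be the unique composition factor in which $P_3$ occurs. Then $P_3$ also occurs in the composition factor $W^\dagger$, and so $W^\dagger\cong W$. Hence $1$ and $Q$ have the same multiplicity in $W$. If $P_d$ did not occur in $W$, then $\dim W$ would be odd.

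On the other hand, since $\ell\equiv1\bmod3$, the substitution for $g=\tau$ interchanges the two primitive cube roots of unity. They thus have the same multiplicity in $W$, and $\dim W$ is even.
\end{proof}

Call $s\in GL(W)$ an \emph{$e$-element} if it has order $r_e$, and $(s-1)W$ is an irreducible $k[s]$-module of dimension $e$. In the situation of Lemma \ref{parity}, suitable powers of $\phi$ act on $W$ as a $3$-element and as a $d$-element, because $r_e$ divides the order of no eigenvalue other than the roots of $P_e$.

The following is a variant of the results of Hall, Liebeck and Seitz on linear groups containing elements of small rank. We use the classification of finite simple groups, and their theorem \cite{HLS} that a finite simple group of Lie type is generated by a number of conjugates of any nontrivial element which is bounded in terms of the Lie rank.

\begin{lemma}\label{group}
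Let $a\ge5$, and let $d$ be a prime which is sufficiently large in terms of $a$. Then every irreducible subgroup $\Pi\le GL(W)$ over $k$ which contains a $3$-element $s_3$ and a $d$-element $s_d$ involves $A_a$.
\end{lemma}

\begin{proof}
We assume $d>144$.

\vspace{2mm}
\textit{First step: we may assume that $\Pi$ is primitive.}
Let $W=\bigoplus W_i$ be a system of imprimitivity over $k$ with as many summands as possible. If $s_e$ moved a summand, then $\rk(s_e-1)\ge r_e-1>e$. So $s_e$ stabilizes all summands, and by the irreducibility of $(s_e-1)W$ it acts nontrivially on exactly one. After conjugating $s_3$ and $s_d$, this is $W_1$ for both. Replace $W$ by $W_1$, and $\Pi$ by the group induced on $W_1$ by its stabilizer. We still have $\dim W\ge d$.

\vspace{2mm}
\textit{Second step: every nonscalar normal subgroup $R$ of $\Pi$ is absolutely irreducible.}
By Clifford's theorem, $R$ spans a simple algebra. The group $\Pi$ acts on its centre $k'$. If $s_e$ acted nontrivially on $k'$, then by Galois descent its fixed space would have dimension $\dim W/r_e$, and again $\rk(s_e-1)\ge r_e-1$. So $s_3$ and $s_d$ are $k'$-linear. Then $[k':k]$ divides both $3$ and $d$, and $k'=k$.

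It follows that $W=W'\otimes W''$, where $R$ acts absolutely irreducibly on $W'$ and $\dim W'\ge2$, and that $s_3=g'\otimes g''$. Arrange the eigenvalues of $s_3$ in the matrix $(\alpha_i\beta_j)$, where the $\alpha_i$ and $\beta_j$ are the eigenvalues of $g'$ and $g''$. Exactly three entries differ from $1$, and these are distinct. Suppose $\dim W''\ge2$. Since $\dim W>9$, after transposing we may assume that there are at least four columns and two rows. Some column consists of $1$'s, so all rows are equal. This contradicts the distinctness of the three entries.

\vspace{2mm}
\textit{Third step: a large simple section.}
Let $Z$ be the group of scalars in $\Pi$, and let $R/Z$ be a minimal normal subgroup of $\Pi/Z$. By the second step, only scalars centralize $R$. Choose $x\in R$ with $g=[s_3,x]\ne1$. Then $g\in R$ and $\rk(g-1)\le6$. In particular $g$ is not a scalar, and $\rk([g,y]-1)\le12$ for all $y\in R$.

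If $R/Z$ were abelian, some $[g,y]$ would be a nontrivial scalar, contradicting $\dim W>12$. So $R/Z$ is a product of $h\ge1$ nonabelian simple groups, permuted transitively by $\Pi$. Their preimages $R_1,\dots,R_h$ commute with each other, since the simple groups are perfect. Thus $W\otimes\bar k$ is a tensor product of representations of the $R_i$, all of the same dimension $b$. For some $i$ and some $y\in R_i$, the element $[g,y]\in R_i$ is nontrivial, and therefore $b^{h-1}\le12$. If $h\ge2$, this gives $\dim W\le144$. Hence $\overline R=R/Z$ is simple.

By absolute irreducibility, $|\overline R|\ge(\dim W)^2\ge d^2$. Moreover, if the images of conjugates $g_1,\dots,g_c$ of $g$ generate $\overline R$, then $\sum_i(g_i-1)W$ is a nonzero $R$-invariant subspace, so $d\le 6c$. By the classification and \cite{HLS}, as $d\to\infty$ the group $\overline R$ is alternating of large degree or classical of large rank. In both cases it involves $A_a$.
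\end{proof}

\subsection{The choice of the cover}
We now construct the element $\phi$. Apply (S3) with $w=v$, and let $\Delta$ be the quotient of the tree by $\Gamma$. The Mumford curve $\Gamma\backslash\cH_v$ has a regular semistable model with dual graph $\Delta$. Each component of its special fibre is a projective line over $\kappa$, and the nodes on it are exactly its $\kappa$-rational points.

\begin{lemma}\label{simple}
If $j$ is sufficiently large, then $\Delta$ has no multiple edges.
\end{lemma}

\begin{proof}
Otherwise some $b\in B_0^\times$ as in (S3) moves a vertex of the tree to distance $2$. Put
$$\delta=\frac{\trd(b)^2-4\nrd(b)}{\nrd(b)}\in F.$$
This is nonzero, since $B_0$ is a division algebra and $b\notin F$. As $B_0$ is totally definite, $|\delta|\le4$ at every real prime. The level conditions show that $\delta$ is integral away from $v$, and divisible by $N^2$ at every prime over $N$. At $v$, a scalar multiple of $b$ is conjugate to an integral matrix whose determinant has valuation $2$, so $v(\delta)\ge-2$. Taking norms gives $N^{2n}q^{-2f}\le4^n$. Since $N\ge3$ and $f/n\to0$, this fails for large $j$.
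\end{proof}

\begin{lemma}\label{cycles}
Let $h\ge1$. Every finite simple graph whose minimum degree is sufficiently large in terms of $h$ has a vertex $x$ with the following property. Given $h$ disjoint pairs of edges at $x$, there are $h$ cycles, one through each pair, any two of which have only the vertex $x$ in common.
\end{lemma}

\begin{proof}
By Jung's theorem \cite{Ju} there is a number $c$ such that, in a $c$-connected graph, any $h$ disjoint pairs of vertices can be joined by disjoint paths. By \cite[Theorem 2.1]{PTT}, a graph of minimum degree greater than $2c^2-1$ has a $(c+1)$-connected induced subgraph which contains some vertex $x$ together with all its neighbours. Remove $x$ from this subgraph, and join the other endpoints of the given edges in pairs.
\end{proof}

\begin{prop}\label{cover}
Let $d\ge7$ be a prime. For all sufficiently large $j$ there are $\theta$ and $\chi$ such that $\Pi_\theta$ contains an element $\phi$ as in Lemma \ref{parity} ii).
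\end{prop}

\begin{proof}
Fix an embedding $\overline F\to\overline F_v$, which identifies $\mu_m$ with $\mu_m(\kappa)$, and fix a faithful $\chi$. Since $f\to\infty$, we may assume that Proposition \ref{frob} applies to $\kappa$ and $\chi|_{\mu_m}$, giving $t,a_1,\dots,a_D$. We may also assume that Lemmas \ref{simple} and \ref{cycles} apply to the $(|\kappa|+1)$-regular graph $\Delta$ with $h=D/2+1$, giving a vertex $x$.

\vspace{2mm}
\textit{First step: construction of $\theta$.}
Choose a coordinate on the component $x$, so that the edges at $x$ are labelled by $\pp^1(\kappa)$. Take cycles as in Lemma \ref{cycles} for the pairs $\{t,\infty\}$ and $\{a_{2i},a_{2i-1}\}$. Define an integral flow on $\Delta$ by sending $2$ units around the first cycle, leaving $x$ along $t$, and one unit around each of the others, leaving $x$ along $a_{2i}$. The outgoing values at $x$ are then the orders of the right hand side of \eqref{eq:curve}. At every other vertex the flow is either zero, or supported on two edges with values prime to $m$.

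Lift the flow to a $\Gamma$-invariant flow on the tree. By van der Put's description of the units on $\cH_v$ \cite[Section 2.7]{FvdP}, it comes from a unit $\xi$ defined over $F_v$ and unique up to a constant. This means that, over each vertex, a constant multiple of $\xi$ reduces to a rational function whose divisor is given by the outgoing values of the flow. By uniqueness, $\xi(\gamma z)=c(\gamma)\xi(z)$ for a homomorphism $c:\Gamma\to F_v^\times$.

Let $E_1$ be obtained from $E_0$ by adjoining all $m$-th roots of its elements. As $q\equiv1\bmod m$, it has ramification index $m$ and residue degree $2m$ over $F_v$. As in the proof of Proposition \ref{ram} e), it contains $K_1$. Since $\Gamma$ is free, $c=c_1^m$ for a homomorphism $c_1:\Gamma\to E_1^\times$. The quotient of the curve $y^m=\xi(z)$ by the action $\gamma(z,y)=(\gamma z,c_1(\gamma)y)$ is a $\mu_m$-torsor over $X_{E_1}$. Its reduction over $x$ shows that it is geometrically nontrivial. Let $\theta$ be its class in $H^1(X_{\overline F_v},\mu_m)=H^1(\overline X,\mu_m)$. Its pullback to $X'_{E_1}$ is a model of $Y$.

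\vspace{2mm}
\textit{Second step: the action of Frobenius.}
Normalize in $Y$ the semistable model of $X'=\Gamma'\backslash\cH_v$ over $E_1$. The local equation $y^m=\xi(z)$ shows that the result is semistable. Let $\Delta_Y$ be the dual graph of its geometric special fibre, and let $Y_i$ be the components. There are two components over $x$. They are interchanged by $-1\in\mu_{2m}$, and over the residue field of $E_1$ each is isomorphic to $C_t$ as a $\mu_m$-cover. All other components are tame covers of a line with at most two branch points, so they have genus $0$.

The group $H^1(\overline Y,k)$ has the usual equivariant filtration with graded pieces
$$H^1(\Delta_Y,k),\qquad\bigoplus_iH^1(Y_i,k),\qquad H_1(\Delta_Y,k)(-1).$$
The $\chi$-part of the middle piece is one copy of $H^1(\overline C_t,k)^\chi$.

Let $\phi$ be the $m$-th power of a Frobenius element of $E_1$. Frobenius commutes with $\mu_m$, and acts trivially on the dual graph $\Delta_Y/\mu_m$ of $X'$. Hence $\phi$ acts trivially on $\Delta_Y$. So $\phi$ acts on the outer pieces as $1$ and as $Q=|\kappa|^{2m^2}$, and $Q$ is also its multiplier. As $q$ has order $3$ modulo $\ell$ and $f$ is a power of $17$, we have $Q\ne1$ in $\ff_\ell$. On $H^1(\overline C_t,k)^\chi$, the element $\phi$ acts as the $2m^2$-th power of the Frobenius of $\kappa$. Its characteristic polynomial there has type $(3,d)$.
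\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Given $a$, choose $d$ as in Lemma \ref{group}, and for large $j$ choose $\theta$ and $\chi$ as in Proposition \ref{cover}. By Proposition \ref{ram} d), the group $\Pi_\theta$ satisfies both hypotheses of Lemma \ref{parity}. Its image on the resulting composition factor involves $A_a$, by Lemma \ref{group}. Since $\Gal(L_\theta/K_1)$ is the quotient of $\Pi_\theta$ by a cyclic group, it involves $A_a$ as well.

Let $L$ be the Galois closure of $L_\theta$ over $\qq$. Then i) holds. Since $F/\qq$ is Galois, ii) follows from Proposition \ref{ram} a) and d). As $F/\qq$ is tame, parts a), c) and d) show that $L/\qq$ is tame away from $m$ and $\ell$. At these two primes, parts b) and e) bound the depth independently of $a$ and $j$. This proves iii), and completes the proof of Theorem \ref{main}.
\end{proof}

\subsection{Basic operations}
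Theorem \ref{main} extends to arbitrary ground fields by base change.

\begin{cor}
Let $k_0$ be a number field and $G$ a finite group. Then infinitely many number fields $M\supseteq k_0$ with $\rd(M)\le C\rd(k_0)$ have an unramified extension with Galois group $G$.
\end{cor}

\begin{proof}
Let $a>[k_0:\qq]$ be so large that $a\ge5$ and $G\le A_a$. Take an unramified $A_a$-extension $L'/M'$ in $\Omega$. The extension $L'k_0/M'k_0$ is unramified, and its Galois group has index less than $a$ in $A_a$, so it is all of $A_a$. The fixed field $M$ of $G$ satisfies $\rd(M)=\rd(L'k_0)\le\rd(L')\rd(k_0)$. Its degree tends to infinity with $a$.
\end{proof}

\end{document}
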